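# The Riemann surface of the eigenvalues of a quartic oscillator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the sheets of the Bender–Wu Riemann surface of the potential $x^4+\alpha x^2$ are connected. The $N$-th eigenvalue is holomorphic in the $\alpha$-plane cut along exactly $4\lfloor N/2\rfloor+2$ radial half-lines. These cuts lead alternately to the eigenvalues with numbers $N+2$ and $N-2$, and the whole surface is obtained by gluing along them. The description holds for every $N$ and in the whole plane.

## 1. Introduction.

For real $\alpha$, let $\lambda_0<\lambda_1<\ldots$ be the eigenvalues of the problem
$$-y''+(x^4+\alpha x^2)y=\lambda y,\qquad y(\pm\infty)=0.\tag{1}$$
A rescaling turns (1) into the anharmonic oscillator $x^2+\beta x^4$ with $\beta=\alpha^{-3/2}$. Let $Z^0$ and $Z^1$ be the sets of $(\alpha,\lambda)\in\mathbf C^2$ for which (1) has an even, respectively odd, eigenfunction.

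Bender and Wu [2] investigated these sets by the WKB method and by computation. They found that levels of the same parity collide at infinitely many complex $\alpha$, and they studied which sheets meet at these points. The numerical picture was developed by Shanley [11], and the WKB picture by Delabaere and Pham [4]. Shapiro and Tater [12] made similar computations for a sextic. We shall use two rigorous results.

**Theorem A** (Loeffel and Martin [9]). *Each $\lambda_N$ extends holomorphically to the sector $|\arg\alpha|<2\pi/3$.*

**Theorem B** (Eremenko and Gabrielov [6, Theorems 1, 2], [7, Theorem 1]). *The curves $Z^0,Z^1$ are non-singular. Continuation of an eigenvalue along any path meets only algebraic ramification points, and finitely many of these lie over each bounded set.*

Simon [14] showed that the ramification points accumulate at infinity. The main result of [6] is that $Z^0$ and $Z^1$ are connected. Its proof describes them as coverings of the sphere of an auxiliary parameter, and does not show how they lie over the $\alpha$-plane. We answer this remaining question of Bender and Wu.

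**Theorem 1.** *There are points $\alpha_{m,n}$, $m,n\ge0$, with arguments $\varphi_{m,n}\in(2\pi/3,\pi)$, such that the half-lines $L_{m,n}=\{u\alpha_{m,n}:u\ge1\}$ have the following properties.*

a) *The function $\lambda_N$ extends holomorphically to the plane cut along those $L_{m,n}$ and $\overline{L_{m,n}}$ for which $2m+n$ equals $N$ or $N-2$.*

b) *If $2m+n=N$, then $\lambda_N$ and $\lambda_{N+2}$ have a common square root ramification point at $\alpha_{m,n}$, and each continues into the other across $L_{m,n}$. The same holds for the conjugate cut. The curves $Z^0,Z^1$ are obtained from the cut planes by this gluing. In particular, they have no other ramification points.*

c) $\varphi_{m,n+2}<\varphi_{m,n}<\varphi_{m+1,n}$.

Thus the ground state has one cut in the upper half-plane, leading to $\lambda_2$. The function $\lambda_2$ has three, which lead in angular order to $\lambda_4,\lambda_0,\lambda_4$, and so on. Connectedness of $Z^0$ and $Z^1$ is not used in the proof, and follows from b). The radius of convergence of the strong coupling expansion of $\lambda_N$, its Taylor series at $\alpha=0$, is the least $|\alpha_{m,n}|$ occurring in a).

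The same cuts govern the behavior at infinity. Put $\varphi_{-1,n}=0$ and $\varphi_{m,-1}=\varphi_{m,-2}=\pi$.

**Theorem 2.** *Let $N=2m+n$. As $\alpha\to\infty$ along a ray,*
$$\lambda_N\sim(2n+1)\sqrt\alpha\quad\text{if}\quad\varphi_{m-1,n}<\arg\alpha<\varphi_{m,n},$$
$$\lambda_N+\alpha^2/4\sim(2m+1)\sqrt{-2\alpha}\quad\text{if}\quad\varphi_{m,n}<\arg\alpha<\varphi_{m,n-2}.$$

Here is the idea of the proof. The eigenvalue condition is a linear equation $D+1\pm iC=0$ between two Wronskians. Each side of the sector $2\pi/3<\arg\alpha<\pi$ carries a real structure, and one of the Wronskians is real for it. We apply the maximum principle on holomorphic curves which join these two real structures. The resulting inequalities imply that, as $\alpha$ moves along a ray, the point $s=\pm iC$ winds around $0$ or around $-1$. After one full turn it is trapped by its own trajectory, as in the Poincaré–Bendixson theorem, and the eigenvalue can no longer collide. This leaves time only for collisions of neighbors.

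Section 2 introduces the Wronskians, and Section 3 contains the inequalities. In Section 4 we treat one ray. In Section 5 we rotate the ray and prove Theorem 1. Theorem 2 is proved in Section 6.

## 2. Preliminaries.

Throughout,
$$\omega=e^{i\pi/3},\qquad\mu=\lambda+\alpha^2/4,\qquad\rho=-\alpha=re^{-i\theta},\qquad\Phi(z)=z^3/3+\alpha z/2.$$
By Theorem A and complex conjugation, the range of interest is $0\le\theta\le\pi/3$. The letters $A,B$ stand for positive numbers which vary from formula to formula.

By [13, Theorem 6.1], the differential equation in (1) has solutions $y_j$, entire in $(z,\alpha,\lambda)$, with asymptotic expansions
$$y_j(z)\sim z^{-1}(1+\ldots)\exp\big((-1)^{j+1}\Phi(z)\big).$$
The expansions hold in closed subsectors of $|\arg z-j\pi/3|<\pi/2$, locally uniformly in the parameters.

Put $Y_j=i^jy_j$ and $[j,k]=(Y_jY_k'-Y_j'Y_k)/(2i)$. Then $[j,j+1]=1$ and $Y_{j+3}(z)=iY_j(-z)$. So $C_j=[j-1,j+1]$ and $D_j=[j,j+3]$ depend only on $j$ modulo 3. The Plücker identity gives the well-known relations [13, 5]
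$$Y_{j-1}+Y_{j+1}=C_jY_j,\qquad C_jC_{j+1}=1+D_{j-1},\qquad D_{j-1}D_{j+1}=1+C_j^2.\tag2$$
We write $C=C_0$, $D=D_1$ and list the properties that we need.

**1.** The substitution $(\alpha,\lambda)\mapsto(\omega^4\alpha,\omega^2\lambda)$ turns $C_j,D_j$ into $C_{j+1},D_{j+1}$. For real parameters, $\overline{C_j}=C_{-j}$ and $\overline{D_j}=D_{-j}$. Hence
$$C\in\mathbf R,\quad|D|^2=1+C^2\qquad\text{if }\alpha,\lambda\text{ are real},\tag3$$
$$D\in\mathbf R,\quad|C|^2=1+D\qquad\text{if }\omega^4\alpha,\ \omega^2\lambda\text{ are real}.\tag4$$
At $\alpha=\lambda=0$ we have $Y_j(0)=e^{ij\pi/6}Y_0(0)$, so $C=\sqrt3$ and $D=2$.

**2.** Let $a_\pm=y_{\pm1}(0)$ and $b_\pm=y'_{\pm1}(0)$. Evaluating the Wronskians at $z=0$ gives
$$a_+b_+=D,\qquad a_-b_-=D_{-1},\qquad a_+b_-=-1-iC,\qquad a_-b_+=-1+iC.\tag5$$
Put $s=iC$ when working with $Z^0$, and $s=-iC$ when working with $Z^1$. Since $Cy_0=i(y_1-y_{-1})$, the equation of either curve in the region $CD\ne0$ is
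$$D+1+s=0.\tag6$$

**3.** Let $R=1+|\alpha|^{1/2}+|\lambda|^{1/4}$. All the functions $a_\pm,b_\pm,C_j,D_j$ are bounded by $\exp O(R^3)$. Indeed, the Liouville–Green approximation [10, Ch. 6] gives this bound for $y_j,y_j'$ at the point $KR\omega^j$, with $K$ a large constant. Gronwall's inequality carries it to $z=0$.

So these functions have order at most $3/4$ in $\lambda$. Their logarithmic derivatives in $\lambda$ are therefore the sums $\sum1/(\lambda-\lambda^*)$ over their zeros $\lambda^*$. No sum is empty: $a_\pm,b_\pm$ vanish at rotated eigenvalues, and $C$ is non-constant by (2).

**4.** Multiply (1) by $\bar y$ and integrate over the line $e^{i\psi}\mathbf R$, $|\psi|<\pi/6$. The choice $\psi=0$ shows that every eigenvalue has the form $A+B\alpha$. The choice $\psi=-\frac14\arg\alpha$ then shows that $\arg\lambda$ lies between $0$ and $\frac12\arg\alpha$ when $|\arg\alpha|<2\pi/3$. This extends to $|\arg\alpha|=2\pi/3$ by continuity. For $0<\theta<\pi/3$, the choice $\psi=-\theta/2$ gives
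$$\mu=A/\rho+B\rho^2.\tag7$$

The zeros of $D_0$ are the eigenvalues. So by property 1,
$$D=0\ \Longrightarrow\ -\lambda=A\omega+B\omega^2\rho.\tag8$$
Likewise, for $0\le\theta\le\pi/3$ the zeros of $D_{-1}$ are different from $0$ and have arguments in $[\pi/2-\theta/2,\,2\pi/3]$.

**5.** We also have
$$C=0\ \Longrightarrow\ -\mu=A+B\rho.\tag9$$
This is an instance of an equivalence of Buslaev and Grecchi [3]; here is a proof. If $C=0$, then $y_1=y_{-1}$. The entire function $u=e^{-\Phi}y_1$ thus has an expansion $z^{-1}+\ldots$ in $|\arg z|<5\pi/6$, and
$$u''+(2z^2+\alpha)u'+(2z+\mu)u=0.$$
For $x>0$ put $f(x)=\frac1{2\pi i}\int e^{xz}u(z)\,dz$, with the contour going to infinity in the directions $\pm3\pi/4$. Then $f(0+)=1$ and $xf'(x)\to0$ as $x\to0$. Shifting the contour to the left shows that $f,f'$ decay exponentially. The equation for $u$ becomes
$$-2(xf')'+(x^2+\rho x+\mu)f=0.$$
Multiplying by $\bar f$ and integrating gives (9).

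By (8) and (9), for $0\le\theta\le\pi/3$ there are continuous branches
$$w=\log D\ \ \text{ on }\ \operatorname{Im}\lambda\ge0,\qquad v=\log C\ \ \text{ on }\ -2\pi/3\le\arg\mu\le\pi/3,$$
which are real at the origin. Here and below, closed sectors include their vertices.

**Proposition 1.** *Let $\lambda=|\lambda|e^{i\phi}$, where $0\le\phi\le\theta\le\pi/3$.*

a) *We have $1+s\neq0$, and $g=w-\log(1+s)$ satisfies $\operatorname{Im}(e^{i\phi}g_\lambda)<0$.*

b) *If $\theta<\pi/3$, then $s\notin(-1,0)$.*

c) *If $\theta<\pi/3$ and $\lambda=0$, then $\operatorname{Re}C>0$. If moreover $\theta=0$, then $\tan(\pi/8)\le C\le\sqrt3$.*

In $g$ we take the branch of the logarithm which is principal at the origin.

*Proof.* a) By (5), $-e^g$ equals $b_+/b_-$ or $a_+/a_-$. By property 4, the zeros of the numerator lie in $\operatorname{Im}(e^{-i\phi}\lambda)\le0$, and those of the denominator in $\operatorname{Im}(e^{-i\phi}\lambda)\ge0$.

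The second inequality is strict. This needs checking only for $\phi=\theta=\pi/3$, and on that ray $D>0$, so $|C|>1$ by (4) and $DD_{-1}=1+C^2\ne0$. The assertion now follows term by term from property 3. This is Bôcher's argument on critical points of rational functions.

b), c) Green's formula on the ray $\arg z=\psi$, where $|\psi\mp\pi/3|<\pi/6$, expresses $-b_\pm\bar a_\pm$ as a combination with positive coefficients of
$$e^{-i\psi},\qquad e^{5i\psi},\qquad\alpha e^{3i\psi},\qquad-\lambda e^{i\psi}.$$
Put $m_\pm=-b_\pm/a_\pm$. Taking $\psi=\pi/3$ and $\psi=(\theta-\pi)/4$, we obtain
$$-\tfrac{2\pi}3\le\arg m_+\le-\theta,\qquad\tfrac{\pi-\theta}4\le\arg m_-\le\tfrac{3\pi+5\theta}4.$$
So the argument of $m_-/m_+=(1+iC)/(1-iC)$ lies in $[\pi/4,11\pi/6]$, which proves b).

When $\lambda=0$, the choices $\psi=\pm\pi/3$ give $|\arg m_\pm|\le\pi/3$. The argument of $m_-/m_+$ then lies in $[\pi/4,2\pi/3]$, which proves c). ∎

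The next proposition is a case of the familiar symplectic property of monodromy, written in coordinates of Fock–Goncharov type [8]. We give a proof because the sign matters.

**Proposition 2.** $w_\alpha v_\lambda-w_\lambda v_\alpha=i\kappa$, *where $\kappa$ is a positive constant.*

*Proof.* The map $(\alpha,\lambda)\mapsto(C_0,C_1,C_2)$ is an immersion (compare Bakken [1]). Indeed, suppose that a derivative $\partial$ in the parameters annihilates all $C_j$ at some point. By (2), the entire function $Y_{j+1}\partial Y_j-Y_j\partial Y_{j+1}$ does not depend on $j$. The asymptotic expansions show that it is $O(1/z)$, so it vanishes. Then $Y_j/Y_{j+1}$ and its Schwarzian derivative are stationary, so $\partial\alpha=\partial\lambda=0$.

By (2), the six forms $\pm\,d\log D_{j\pm1}\wedge d\log C_j$ coincide. Denote them by $J\,d\alpha\wedge d\lambda$. Where both members of a pair $(C_j,D_{j\pm1})$ are non-zero, (2) expresses all $C_k$ holomorphically through this pair. So $J$ is holomorphic and non-zero there.

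At any other point, (2) forces either all $C_j=0$ or all $C_j=\pm i$. Such points are isolated, so $J$ is an entire function without zeros. By property 3 its order is at most $3/4$ in $\lambda$ and $3/2$ in $\alpha$. Hence $J=e^{k_0+k_1\alpha}$, and the symmetry in property 1 gives $k_1=0$.

At the origin, (3) and (4) give $w_\lambda=\frac34(1-i\sqrt3)v_\lambda$ and $w_\alpha=\frac34(1+i\sqrt3)v_\alpha$. So $J=\frac{3\sqrt3}2\,i\,v_\alpha v_\lambda$. Here $v_\lambda>0$ by (9), and $v_\alpha\ge0$ by Proposition 1 c). ∎

## 3. Inequalities in a half-strip.

For $0<\theta<\pi/3$ we introduce real coordinates $c,t$ in the $\lambda$-plane by
$$\lambda=\frac t\rho-\frac{c\rho^2}4,\qquad\text{so that}\qquad\mu=\frac t\rho+\frac{(1-c)\rho^2}4.\tag{10}$$
Let $M$ be the set where $0\le c\le1$ and $t\ge0$. Over each $\alpha$ it is a half-strip.

For fixed $c,t$ in this range, (10) is a holomorphic curve over the sector $0\le\theta\le\pi/3$. We call it a *leaf*, and a dot will denote $\rho\,d/d\rho$ along it. On the side $\theta=0$ of a leaf, (3) holds and $v$ is real. On the side $\theta=\pi/3$, (4) holds and $w$ is real.

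We use the Phragmén–Lindelöf principle in the following form. Suppose that a harmonic function on a leaf is continuous and non-negative on the sides, and is at least $-o(r^3+r^{-3})$ as $r\to0,\infty$. Then it is positive or identically zero.

Put $p=w_\lambda/\rho$ and $q=v_\lambda/\rho$. Proposition 2 becomes
$$d\log\rho=\frac i\kappa\,(q\,dw-p\,dv).\tag{11}$$

**Proposition 3.** *In $M$,*
$$\tfrac32\theta-\tfrac\pi2<\arg p<0<\arg q<\tfrac32\theta.$$

*Proof.* Put $\sigma=\omega\rho$, so that $0\le\arg\sigma\le\pi/3$. By property 3, (8) and (9),
$$p=\sum\frac1{t+c\sigma^3/4+A\sigma+B\sigma^2},\qquad q=\sum\frac1{t+(1-c)\rho^3/4+A\rho+B\rho^2}.\tag{12}$$
Thus $\operatorname{Im}p<0$, except that $p>0$ for $\theta=\pi/3$. Likewise $\operatorname{Im}q>0$, except that $q>0$ for $\theta=0$. So $\arg p$ and $\arg q$ are bounded harmonic functions on each leaf.

Differentiating (3) and (4) in $\lambda$ gives
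$$\operatorname{Re}p=\frac{C^2}{1+C^2}\,q>0\quad(\theta=0),\qquad\operatorname{Re}q=\frac{D}{2(1+D)}\,p>0\quad(\theta=\pi/3).\tag{13}$$
The maximum principle completes the proof. ∎

**Proposition 4.** *On a fixed leaf, uniformly in $\theta$,*
$$|p|^{-1}+|q|^{-1}=O(r^{3/2}+r^{-3/2}),\qquad|\dot v|+|\dot w|=O(r^{3/2}+r^{-3/4}).$$
*As $r\to\infty$, we have $\dot v=o(r^{3/2})$ if $c=0$, and $\dot w=o(r^{3/2})$ if $c=1$.*

*Proof.* When $r$ is large or small, one term dominates in each formula (10). So by (8) and (9), the leaf extends there over a slightly wider sector in which $C,D\neq0$ and the arguments of $p,q$ are bounded. Consequently $|p|$ and $|q|$ vary by bounded factors on the arcs $r=\mathrm{const}$.

The functions $p^2,q^2$ map a sector of opening $\pi/3$ into half-planes. The Schwarz lemma gives the first estimate on the bisector, and hence everywhere.

Property 3 bounds $\operatorname{Re}v$ and $\operatorname{Re}w$ from above. By (3) and (4), each of them is non-negative on one side of the leaf. Harnack's inequality gives the second estimate.

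For the last statement put $\rho=r\xi$ and $\lambda=r^2\ell$, with $\xi$ near the arc $\{e^{-i\theta}:0\le\theta\le\pi/3\}$ and $|\ell|$ small. The functions $r^{-3/2}v$ of $(\xi,\ell)$ are holomorphic by (9), and their real parts are bounded above. By Proposition 1 c) they tend to $0$ for $\ell=0$, $\xi>0$. So they are locally bounded, and every limit vanishes on $\ell=0$. Cauchy's estimates give $\dot v=o(r^{3/2})$ for $c=0$.

The same argument applies to $w$, with $\mu=r^2\ell$. On the side $\theta=\pi/3$, $\mu=0$, we have $D=-y_0(0)y_0'(0)$ for the equation $y''=(x^2+r/2)^2y$. This tends to $1$ by the Liouville–Green approximation. ∎

Now fix $\theta\in(0,\pi/3)$, so that $M$ is three-dimensional, with coordinates $r,c,t$. For $f=v,w,g$, let $X_f$ be the vector field along which $d\log r=1$ and $df=0$. Let $Q_1,\ldots,Q_4$ be the open quadrants. By (11) and Proposition 3,
$$X_w(v)=i\kappa/p\in Q_2,\qquad X_v(w)=-i\kappa/q\in Q_3.\tag{14}$$

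**Proposition 5.** a) *On the faces $c=0$ and $c=1$ of $M$, we have $X_w(c)>0>X_v(c)$.*

b) *On the face $t=0$, we have $X_w(t)>0$ and $X_v(t)>0$.*

c) *On the face $c=0$, we have $X_g(c)>0$.*

*Proof.* Put $\eta_f=-\rho\dot f/f_\lambda$, a holomorphic function on the leaf. By (10), $X_f(t)-\rho^3X_f(c)/4=\eta_f$. So $X_f(c)$ has the sign of $\operatorname{Im}\eta_f$, and $X_f(t)$ has the sign of $\operatorname{Im}(\eta_f/\rho^3)$.

By (11),
$$\eta_w-\eta_v=i\kappa/(pq).$$
This has positive imaginary part on the leaf and on its sides. Also $\eta_v$ is real for $\theta=0$, and $\eta_w$ is real for $\theta=\pi/3$. Hence $\operatorname{Im}\eta_w\ge0\ge\operatorname{Im}\eta_v$ on both sides, and each inequality is strict on one side.

a) By Proposition 4, both $\eta_v$ and $\eta_w$ are $o(r^{-3})$ at $0$, and one of them is $o(r^3)$ at infinity. The inequality $\operatorname{Im}\eta_w>\operatorname{Im}\eta_v$ supplies the required one-sided bound for the other. So the Phragmén–Lindelöf principle applies to $\operatorname{Im}\eta_w$ and to $-\operatorname{Im}\eta_v$.

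b) The factor $\rho^3$ is positive for $\theta=0$ and negative for $\theta=\pi/3$. So $\eta_w/\rho^3$ and $\eta_v/\rho^3$ both have non-negative imaginary parts on the sides. They are $O(1)$ at infinity, and $O(1/r)$ at $0$ because $t=0$. The same principle applies.

c) Put $\chi=s/(1+s)$ and $h=g_\lambda/\rho=p-\chi q$. By Proposition 1 a), $\operatorname{Im}h<0$. Formula (11) gives
$$\eta_g-\eta_v=\frac{i\kappa}{qh},\qquad\eta_g-\eta_w=\frac{i\kappa\chi}{ph}.$$
For $\theta=0$, the function $g$ is purely imaginary by (3), so $\eta_g$ is real. For $\theta=\pi/3$, we use (13) with $1+D=|s|^2$ and get
$$\operatorname{Im}\eta_g=\frac\kappa{|h|^2}\left(\operatorname{Re}\chi-|\chi|^2\,\frac{|s|^2-1}{2|s|^2}\right)=\frac\kappa{2|h|^2}>0.$$

The argument of $\eta_g-\eta_v$ lies in $(0,3\pi/2)$, and we have just seen that it is at most $\pi$ on the sides. So it is at most $\pi$ everywhere. Hence $\operatorname{Im}\eta_g\ge\operatorname{Im}\eta_v\ge-o(r^3+r^{-3})$, and the principle gives $\operatorname{Im}\eta_g>0$. ∎

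These facts allow us to compare points with different $r$.

**Proposition 6.** *Let $P_1,P_2\in M$ be distinct points with the same $\theta$, and let $\Delta v,\Delta w$ be the increments from $P_1$ to $P_2$. If $r_1=r_2$, then $\Delta w\ne0$ and $\Delta v/\Delta w\in Q_1$. If $r_1<r_2$, then*
$$\Delta w\in\overline{Q_2}\Rightarrow\operatorname{Re}\Delta v<0,\qquad\Delta w\in\overline{Q_1}\Rightarrow\operatorname{Im}\Delta v>0,\tag{15}$$
$$\Delta v\in\overline{Q_3}\Rightarrow\operatorname{Re}\Delta w<0,\qquad\Delta v\in\overline{Q_4}\Rightarrow\operatorname{Im}\Delta w<0,\tag{16}$$
*where the bars denote closures.*

*Proof.* If $r_1=r_2$, integration along the segment from $P_1$ to $P_2$ gives
$$\Delta w=\tilde p\,\rho\Delta\lambda,\qquad\Delta v=\tilde q\,\rho\Delta\lambda.\tag{17}$$
The averages $\tilde p,\tilde q$ obey the inequalities of Proposition 3, which proves the first assertion.

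Let $r_1<r_2$, and follow $X_w$ from $P_1$. By Proposition 5, the trajectory can leave $M$ only through the face $c=1$. If it reaches this face before $r_2$, continue inside the face, along the convex combination of $X_w$ and $X_v$ which is tangent to it.

The resulting curve does not escape to $t=\infty$. Indeed, $\operatorname{Re}w$ does not increase along it. On the other hand, (12) and Proposition 3 give $\partial_t\operatorname{Re}w=\operatorname{Re}p\ge\mathrm{const}/(1+t)$ for $r_1\le r\le r_2$.

So the curve arrives at a point $P'$ with $r=r_2$. Let $\delta v,\delta w$ be the increments along it. By (14), $\delta v\in Q_2$. Either $\delta w=0$, or $\delta w\in Q_3$ and $P'$ lies on the face $c=1$. The first assertion, applied to $P'$ and $P_2$, gives
$$\Delta v=\delta v+\tau(\Delta w-\delta w),\qquad\tau\in Q_1.$$
If $\delta w=0$, this yields (15).

Otherwise $\operatorname{Im}\rho(\lambda(P_2)-\lambda(P'))\le0$, so by (17) the number $\Delta w-\delta w$ is not in $\overline{Q_1}\setminus\{0\}$. If $\operatorname{Im}\Delta w\ge0$, its imaginary part is positive, so it lies in $Q_2$. Then $\operatorname{Re}\Delta w<0$ and $\operatorname{Re}\Delta v<0$, and (15) holds again.

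To obtain (16), repeat the argument with $(\bar v,\bar w,1-c)$ in place of $(w,v,c)$. ∎

**Proposition 7.** *In $M$ we have $\operatorname{Im}v>-\pi/2$ and $\operatorname{Im}w<\pi$. For $r\ge1$,*
$$\operatorname{Im}v\ge\delta\,c\,r^{3/2}-\pi/2,\qquad-\operatorname{Im}w\ge\delta\,(1-c)\,r^{3/2}-\pi,$$
*where $\delta>0$ can be chosen locally uniformly in $\theta\in(0,\pi/3)$.*

*Proof.* At $\lambda=0$ we have $\operatorname{Im}v>-\pi/2$ by Proposition 1 c).

For real $\alpha\le0$, the point $\mu=0$ is never an eigenvalue. So by (3), (6) and continuity from the origin, both numbers $\operatorname{Im}w\pm\arctan C$ stay in $(-\pi,\pi)$ there. On the other side of the leaf $\mu=0$ we have $\operatorname{Im}w=0$. By the Phragmén–Lindelöf principle, $\operatorname{Im}w<\pi$ on this leaf.

By Proposition 3, $\operatorname{Im}v$ and $-\operatorname{Im}w$ increase with $t$. The derivatives $\partial_cv=-\rho^3q/4$ and $\partial_cw=-\rho^3p/4$ have arguments in a compact subset of $(0,\pi)$. For $t=0$ and $r\ge1$, their moduli are at least $\mathrm{const}\cdot r^{3/2}$ by the Schwarz lemma, uniformly in $c$. Integration from $c=0$, respectively from $c=1$, finishes the proof. ∎

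## 4. The eigenvalues over one ray.

Fix $\epsilon\in\{0,1\}$ and $\theta\in(0,\pi/3)$. Let $\Gamma$ be the part of $Z^\epsilon$ over the ray $\arg\alpha=\pi-\theta$, oriented by increasing $r$. It is a graph whose *vertices* are the ramification points. Incoming and outgoing edges alternate around each vertex.

A *path* is a lift of the whole ray to $\Gamma$. We say that it *issues from $N$* if it starts at $(0,\lambda_N(0))$. By Theorem B, every point of $\Gamma$ lies on a path.

By property 4, on $\Gamma$ we have $\operatorname{Im}\lambda>0$, $t>0$ and $c<1$ for $r>0$. So $v,w$ are defined and (6) holds. By Proposition 2, $s$ is a local coordinate on $Z^\epsilon$ near $\Gamma$.

Call a point of $\Gamma$ a *crossing* if $s\in(-1,0)$. Points with $c\le0$ satisfy $0<\arg\lambda\le\theta$, so by Proposition 1 they are neither vertices nor crossings. The function $g$ is locally constant on $Z^\epsilon$. Hence, by Proposition 5 c), a path which has entered $M$ stays in $M$.

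At a crossing, $|C|+|D|=1$ and
$$\operatorname{Im}w=-(2m+1)\pi,\qquad\operatorname{Im}v=(n+\tfrac12)\pi,$$
with integers $m$ and $n\equiv\epsilon\pmod2$. We call $(m,n)$ the *type* of the crossing. Proposition 7 gives $m,n\ge0$.

On $Z^\epsilon$, formula (11) reads
$$\frac{d\log\rho}{ds}=\frac i\kappa\left(\frac q{1+s}-\frac ps\right).$$
At a crossing this has positive imaginary part. So a crossing is not a vertex, and $s$ passes through it transversally, from the upper half-plane to the lower one.

At all other points of $\Gamma$ we define the *index* $\nu$ by
$$\pi(\nu+\tfrac12)=\operatorname{Im}(v-w)-\operatorname{Arg}\frac s{1+s},$$
with the principal value of the argument. By (6), $\nu$ is an integer. It is constant between crossings, and it jumps from $2m+n$ to $2m+n+2$ at a crossing of type $(m,n)$.

A path issuing from $N$ starts with index $N$. Indeed, for $\alpha=0$ and $\lambda\ge0$, the function $g$ is purely imaginary and $\operatorname{Im}g$ decreases from $\mp\pi/3$. So $g=-i\pi(2\lfloor N/2\rfloor+1)$ at $\lambda_N(0)$, and this gives $\nu=N$.

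We also have the following bound.

$(*)$ *On the points of a given index, $r$ is bounded, locally uniformly in $\theta$.*

In $M$ this follows from Proposition 7. Before a path issuing from $N$ enters $M$, the function $g$ keeps its initial value. But there, by Propositions 1 and 7,
$$-\operatorname{Im}g(\alpha,\lambda)\ge-\operatorname{Im}g(\alpha,0)\ge\delta r^{3/2}-2\pi\qquad(r\ge1).$$
This proves $(*)$. In particular, every path has infinitely many crossings.

**Proposition 8.** a) *If two distinct points of $\Gamma\cap M$ are not crossings and have the same $s$, then their indices differ by at least $4$.*

b) *Of two distinct crossings with the same $m$, one has larger $r$, larger $n$ and larger $s$. Of two distinct crossings with the same $n$, one has larger $r$, larger $m$ and smaller $s$. In particular, a crossing is determined by its type.*

*Proof.* a) Here $\Delta v,\Delta w\in2\pi i\mathbf Z$. Proposition 6 excludes $r_1=r_2$. For $r_1<r_2$ it gives $\operatorname{Im}\Delta w<0<\operatorname{Im}\Delta v$. So $\operatorname{Im}(v-w)$ increases by at least $4\pi$.

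b) Suppose that $m$ is the same, so that $\Delta w$ is real. Since $|C|+|D|=1$, the numbers $\Delta w$ and $\operatorname{Re}\Delta v$ have opposite signs or both vanish. This excludes $r_1=r_2$. For $r_1<r_2$, (15) gives first $\Delta w>0$ and then $\operatorname{Im}\Delta v>0$. The other case follows in the same way from (16). ∎

**Proposition 9.** *Along a path, the types of consecutive crossings differ either always by $(0,2)$ or always by $(1,0)$.*

*Proof.* Let $s_1,s_2$ be the values of $s$ at two consecutive crossings. By Proposition 8 a), $s$ is injective on the open arc between them. Close its image by the segment from $s_2$ to $s_1$ to get a Jordan curve $\gamma$.

Along the arc, $\operatorname{Arg}(s/(1+s))$ changes from $-\pi$ to $\pi$. So the winding numbers of $\gamma$ about $0$ and $-1$ are $(1,0)$ or $(0,-1)$. The type changes by $(0,2)$ or by $(1,0)$, respectively.

In the first case, $s_1<s_2<0$ by Proposition 8 b). The interval $(s_2,0]$ is inside $\gamma$, and so are the points of the lower half-plane near $s_2$. Thus the next arc of the path starts inside $\gamma$. It cannot meet the preceding arc, by Proposition 8 a), and it meets $[-1,0]$ only at its ends. Therefore the next Jordan curve lies in the closed region bounded by $\gamma$, and does not surround $-1$. So the next step is again $(0,2)$.

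The second case is symmetric. ∎

**Proposition 10.** *There are no vertices of index $0$ or $1$, and for each $N\ge0$ there is at most one vertex of index $N+2$. Such a vertex has exactly two incoming edges, on the paths issuing from $N$ and from $N+2$. No path through it contains another vertex.*

*Proof.* First, *two different oriented arcs without crossings cannot have both endpoints in common.* Otherwise we may assume that they meet only at their endpoints, which are then vertices. By Proposition 8 a), $s$ maps their union onto a Jordan curve disjoint from $[-1,0]$. At the final vertex there are outgoing edges on both sides of this curve. Follow one on the side which does not contain $[-1,0]$. It must meet the curve before its next crossing, contrary to Proposition 8 a).

So different edges leaving a vertex lead to different next crossings, which have different types. By Proposition 9, *a path has at most one crossing before any of its vertices.* Hence every path through a vertex of index $\nu$ issues from $\nu$ or from $\nu-2$.

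The paths issuing from $\nu$ coincide up to their first vertex. If this vertex has index $\nu$, its other incoming edges must come from $\nu-2$. It follows that every vertex of index $\nu$ lies on some path issuing from $\nu-2$, and so $\nu\ge2$. It also follows that no vertex of larger index can come after it, since that vertex would be preceded by two crossings on one path.

Now let $V$ be a vertex of index $N+2$ with the least $r$. No vertex precedes it. So it has exactly two incoming edges, and all paths issuing from $N$ or $N+2$ pass through it. Another vertex of index $N+2$ would be joined to $V$ by two different arcs without crossings, which is impossible. ∎

## 5. Rotation of the ray. Proof of Theorem 1.

Let $\Theta_N$ be the set of $\theta\in(0,\pi/3)$ for which a vertex of index $N+2$ exists, and put $\Theta_{-1}=\Theta_{-2}=\emptyset$. By $(*)$ and Theorem B, these sets have no accumulation points in $(0,\pi/3)$. By Proposition 10, $\Theta_{N-2}$ and $\Theta_N$ are disjoint.

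For $\theta\notin\Theta_{N-2}$, the path issuing from $N$ reaches its first crossing without meeting a vertex. Let $T_N(\theta)$ be the type of this crossing. Its entries satisfy $2m+n=N$. By transversality, $T_N$ is locally constant.

**Proposition 11.** *Let $\theta_0\in\Theta_N$ and $T_N(\theta_0)=(m,n)$. As $\theta$ increases through $\theta_0$, the type $T_{N+2}$ changes from $(m+1,n)$ to $(m,n+2)$.*

*Proof.* Let $s_1$ be the value of $s$ at the crossing of type $(m,n)$. The two edges leaving the vertex lead to the crossings of types $(m,n+2)$ and $(m+1,n)$.

The first edge belongs to a Jordan curve $\gamma$ as in Proposition 9, with the interior on its left. The second ends in $(-1,s_1)$, which is outside $\gamma$, and by Proposition 8 a) it does not meet $\gamma$ after the vertex. So, seen from the path issuing from $N$, the second edge is the one on the right.

For $\theta$ slightly larger than $\theta_0$, the line $\log\rho=\log r-i\theta$ runs to the right of the original line. So the path issuing from $N$ turns right near the ramification point, and the path issuing from $N+2$ follows the other edge. For $\theta<\theta_0$ the roles are exchanged. ∎

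The entries of all types are non-negative, so each $\Theta_N$ is finite.

There are no ramification points over the real axis. There are none over the ray $\arg\alpha=2\pi/3$ either: on it the eigenvalues satisfy $0\le\arg\lambda\le\pi/3$, so $CD\neq0$ and Proposition 1 a) applies. Together with Theorem A, this shows that $\lambda_N$ continues along all rays from the origin except finitely many.

We shall use a consequence of the gradient estimate for harmonic functions.

$(**)$ *If a zero-free holomorphic function has bounded argument in a sector near infinity, then its modulus varies by a bounded factor on the arcs $r=\mathrm{const}$ of each closed subsector.*

We also need the standard harmonic approximations on the real axis, as $r\to+\infty$:
$$\lambda_N(r)\sim(2N+1)\sqrt r,\qquad\lambda_N(-r)+r^2/4\sim(2\lfloor N/2\rfloor+1)\sqrt{2r}.\tag{18}$$

**Proposition 12.** *Let $N=2K+\epsilon$. Then $T_N=(K,\epsilon)$ for $\theta$ near $0$, and $T_N=(0,N)$ for $\theta$ near $\pi/3$.*

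*Proof.* Consider the numbers $j\le N$ of parity $\epsilon$. The functions $\lambda_j+\alpha^2/4$ are holomorphic in a sector about the negative axis, and have bounded arguments by (7). By $(**)$ and (18), they are $O(\sqrt r)$ for small $\theta$. So $c\to1$ along the corresponding paths, and $\operatorname{Im}v\to+\infty$ by Proposition 7.

By Proposition 9, $m$ is then constant along the path issuing from $j$; call its value $m_j$. These paths have no vertices, so they are disjoint. As a crossing is determined by its type, the $m_j$ are distinct. Since $0\le m_j\le\lfloor j/2\rfloor$, we get $m_j=\lfloor j/2\rfloor$.

Similarly, the $\lambda_j$ are holomorphic in a sector slightly wider than $|\arg\alpha|\le2\pi/3$, and $|\arg\lambda_j|<\pi$ there. So $\lambda_j=O(\sqrt r)$ for $\theta$ near $\pi/3$. Then $c\to0$ and $\operatorname{Im}w\to-\infty$, so $n$ is constant along each path. Its values $n_j$ are distinct, have parity $\epsilon$, and satisfy $0\le n_j\le j$. Hence $n_j=j$. ∎

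*Completion of the proof of Theorem 1.* By Propositions 11 and 12, for each pair $m,n\ge0$ with $2m+n=N$ there is exactly one angle $\theta_{m,n}\in\Theta_N$ at which $T_{N+2}$ changes from $(m+1,n)$ to $(m,n+2)$. These angles exhaust $\Theta_N$. Let $\alpha_{m,n}$ be the projection of the corresponding vertex, so that $\varphi_{m,n}=\pi-\theta_{m,n}$.

In the upper half-plane, the radial continuation of $\lambda_N$ is stopped precisely at the vertices of index $N$ and $N+2$. This and complex conjugation give a).

By Proposition 10, the projection to the $\alpha$-plane has local degree two at each vertex. Since the curve is non-singular, $\lambda$ is a local coordinate there, so the singularity is a square root. The two outgoing edges contain no further vertices. They carry the boundary values of $\lambda_N$ and $\lambda_{N+2}$ on the cut, and these values are exchanged between the two banks. Finally, every point of $Z^0\cup Z^1$ lies on the lift of a ray from the origin. This proves b).

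By Proposition 11, $T_N(\theta_{m,n})=(m,n)$. The function $T_N$ takes this value exactly on the open interval from $\theta_{m,n-2}$ to $\theta_{m-1,n}$, where a missing endpoint is replaced by $0$ or $\pi/3$. So $\theta_{m,n-2}<\theta_{m,n}<\theta_{m-1,n}$, which is c). ∎

## 6. Behavior at infinity.

*Proof of Theorem 2.* Let $N=2m+n$. Start from $\lambda_N$ in the sector $\varphi_{m,n}<\arg\alpha<\varphi_{m,n-2}$, with $|\alpha|$ large, and increase $\arg\alpha$. By Theorem 1 we cross $L_{m,n-2},L_{m,n-4},\ldots$ in turn, and we reach the negative axis on the sheet of $\lambda_{2m+\epsilon}$.

Together with the conjugate sectors, this gives one holomorphic branch of $\mu$ in a sector about the negative axis, near infinity. Its argument is bounded by (7). By $(**)$ and (18), the ratio $\mu/\sqrt{-2\alpha}$ is bounded in closed subsectors, and tends to $2m+1$ along the axis. By Vitali's theorem it has the same limit along every ray of the sector.

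If instead we start in $\varphi_{m-1,n}<\arg\alpha<\varphi_{m,n}$ and decrease $\arg\alpha$, we cross $L_{m-1,n},\ldots,L_{0,n}$ and reach the positive axis on the sheet of $\lambda_n$. The same reasoning applies to $\lambda/\sqrt\alpha$, whose limit on that axis is $2n+1$. ∎
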